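\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\ang}[1]{\langle#1\rangle}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}

\title{Singularity of discrete random matrices beyond the leading term}
\author{Claude}
\date{Autonomous unpublished manuscript}

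\begin{document}

\begin{abstract}
Let $M_n(\xi)$ be an $n\times n$ matrix whose entries are drawn independently from a non-constant, finitely supported real distribution $\xi$ of entropy $H(\xi)$. We prove that for some $K=K(\xi)$, the probability that $M_n(\xi)$ is singular although every $K$ rows and every $K$ columns are linearly independent is at most $\exp(-(2H(\xi)-o_n(1))n)$. The exponent is twice the one at which earlier methods stop. This has the following consequences.
\begin{itemize}
\item A uniformly random sign matrix is singular with probability
\[4\binom n2\Big(\frac12\Big)^n+16\binom n4\Big(\frac38\Big)^n+64\binom n6\Big(\frac5{16}\Big)^n+256\binom n8\Big(\frac{35}{128}\Big)^n+\Big(\frac14+o_n(1)\Big)^n.\]
The first term is a recent theorem of Hu, Song, and Wu. The second was conjectured by Kahn, Koml\'os, and Szemer\'edi, and the next two by Arratia and DeSalvo.
\item For every $\xi$, we determine up to a factor $1+O(e^{-cn})$ the probability that $M_n(\xi)$ is singular without having a zero row or column, or two rows or columns which agree up to sign.
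\end{itemize}
The main new ingredient is a gap principle, based on comparing the arithmetic heights of the left and right null vectors.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Call a real random variable $\xi$ \emph{discrete} if it takes finitely many values and is not constant, and write $M_n(\xi)$ for the $n\times n$ matrix filled with independent copies of $\xi$. The simplest cause of singularity is the event $\mc E$ that some row or column vanishes, or that two rows or two columns agree up to sign. By work of Jain, Sah, and Sawhney \cite{JSS21} for non-uniform $\xi$, and of Hu, Song, and Wu \cite{HSW26} for uniform $\xi$, it is now known that
\[\mb P[M_n(\xi)\text{ is singular}]=(1+o_n(1))\mb P[\mc E].\]
What makes the matrix singular when $\mc E$ fails? One expects the answer to be a linear dependency among a few more rows or columns. Let $B_n$ denote the matrix with uniform $\pm1$ entries, and let $\mc S_K$ be the event that the matrix under discussion has a left or right null vector with at most $K$ nonzero coordinates.

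\begin{conjecture}[Kahn, Koml\'os, and Szemer\'edi \cite{KKS95}]\label{conj:kks}
We have
\[\mb P[B_n\text{ is singular}]-4\binom n2\Big(\frac12\Big)^n=(1+o_n(1))\,16\binom n4\Big(\frac38\Big)^n.\]
\end{conjecture}

\begin{conjecture}[Arratia and DeSalvo {\cite[Conjecture~2]{AD13}}]\label{conj:ad}
For every $r>0$ there is $K$ such that $\mb P[B_n\text{ is singular}\wedge\mc S_K^c]=o(r^n)$.
\end{conjecture}

Our main result gives Conjecture~\ref{conj:ad} for all $r>1/4$, and it applies to every discrete distribution. Here $H(\xi)$ is the Shannon entropy, taken with natural logarithms.

\begin{theorem}\label{thm:main}
For every discrete $\xi$ there is $K=K(\xi)$ such that
\[\mb P[M_n(\xi)\text{ is singular}\wedge\mc S_K^c]\le\exp\big(-(2H(\xi)-o_n(1))n\big).\]
\end{theorem}

The event $\mc S_K$ is easy to analyze by inclusion--exclusion. For sign matrices we obtain Conjecture~\ref{conj:kks} along with two further terms.

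\begin{corollary}\label{cor:signs}
For every $\epsilon>0$,
\begin{align*}
\mb P[B_n\text{ is singular}]&=4\binom n2\Big(\frac12\Big)^n+16\binom n4\Big(\frac38\Big)^n+64\binom n6\Big(\frac5{16}\Big)^n\\
&\qquad+256\binom n8\Big(\frac{35}{128}\Big)^n+O_\epsilon\Big(\Big(\frac14+\epsilon\Big)^n\Big).
\end{align*}
\end{corollary}

For general $\xi$, the exponent $2H(\xi)$ is always large enough to isolate the term which follows $\mb P[\mc E]$. Let $\xi'$ be an independent copy of $\xi$.

\begin{corollary}\label{cor:general}
For every discrete $\xi$ there are $c_\xi>0$, a nonzero polynomial $Q_\xi$, and a number $\beta_\xi$ with $e^{-2H(\xi)}<\beta_\xi<\mb P[\xi=\xi']$ such that
\begin{equation}\label{eq:next}
\mb P[M_n(\xi)\text{ is singular}]=\mb P[\mc E]+(1+O(e^{-c_\xi n}))\,Q_\xi(n)\beta_\xi^n.
\end{equation}
In particular, whether or not $\xi$ is uniform on its support,
\begin{equation}\label{eq:jss}
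\mb P[M_n(\xi)\text{ is singular}]=2n\mb P[\xi=0]^n+(1+O(e^{-c_\xi n}))\,n(n-1)\big(\mb P[\xi=\xi']^n+\mb P[\xi=-\xi']^n\big).
\end{equation}
\end{corollary}

Explicit descriptions of $\beta_\xi$ and $Q_\xi$ are given in Section~\ref{sub:corollaries}.

\begin{remark}
We comment on the sharpness and scope of these results.
\begin{itemize}
\item The base $1/4$ in Corollary~\ref{cor:signs} is optimal. By \cite[Theorem~1]{AD13}, the remainder is at least $(4/3-o_n(1))n^54^{-n}$. Our proof also yields the first four assertions of \cite[Conjecture~1]{AD13}.
\item We do not prove Conjecture~\ref{conj:ad} for $r\le1/4$. The obstacle is described at the end of Section~\ref{sec:gap}.
\item Our argument concerns exact singularity. It does not improve the bounds of \cite{JSS21,HSW26} on the least singular value at positive thresholds.
\end{itemize}
\end{remark}

\subsection{Previous work}
Koml\'os \cite{Kom67} showed that the singularity probability tends to zero, and Kahn, Koml\'os, and Szemer\'edi \cite{KKS95} that it does so exponentially. After improvements of the base in \cite{TV06,TV07,BVW10}, Tikhomirov \cite{Tik20} obtained $(1/2+o_n(1))^n$ for $B_n$. Litvak and Tikhomirov \cite{LT22} found the leading term for sufficiently sparse Bernoulli matrices.

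Jain, Sah, and Sawhney \cite[Theorem~1.2, Corollary~1.3]{JSS21} proved \eqref{eq:jss} when $\xi$ is not uniform on its support. They bound the contribution of unstructured null vectors by $e^{-(H(\xi)-o_n(1))n}$, which is exponentially smaller than $\mb P[\xi=\xi']^n$ exactly in the non-uniform case. For $\xi$ uniform on $k$ points, Hu, Song, and Wu \cite{HSW26} obtained the main term, which has order $n^2k^{-n}$, with error $O_\epsilon(n^{1+\epsilon}k^{-n})$. To our knowledge this was the best estimate available. For $B_n$ it does not distinguish $2n^22^{-n}$ from $2n(n-1)2^{-n}$.

In these works one exposes $n-1$ rows and bounds the chance that the last row lies in their span by a concentration function of the normal vector. That function is never smaller than the probability of a single typical row, which is $e^{-(H(\xi)+o_n(1))n}$. Conjecture~\ref{conj:kks} lies beyond this barrier.

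\subsection{Overview of the techniques}
We show that $n-2$ rows already determine the null vector, up to $e^{o(n)}$ choices. Each of the \emph{two} remaining rows then contributes a factor of about $e^{-H(\xi)n}$. For this discussion, suppose that $M=M_n(\xi)$ has integer entries and rank $n-1$.

\textbf{The gap principle}: Let $x,y$ be primitive integer vectors with $Mx=0$ and $y\tp M=0$. By transposing, we may assume $\snorm x_\infty\le\snorm y_\infty$. Delete rows $i$ and $j$, and let $x'$ be an integer vector, not parallel to $x$, which is orthogonal to the remaining rows. Then $Mx'$ is a nonzero integer vector supported on $\{i,j\}$ and orthogonal to $y$, so
\[\snorm{Mx'}_\infty\ge\frac{\max(|y_i|,|y_j|)}{\gcd(y_i,y_j)}.\]
If the right side is at least $e^{-o(n)}\snorm y_\infty$ and $x'$ is no longer than $x$, then the angle between $x$ and $x'$ is at least $e^{-o(n)}$. A plane has room for only $e^{o(n)}$ such directions. Sorting singular integer matrices by the size of a primitive null vector goes back to Katznelson \cite{Kat93}, in the opposite regime of fixed dimension and large entries.

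\textbf{Common divisors}: The coordinates of $y$ may be as large as $n^{\Theta(n)}$, and we need two of them with greatest common divisor $e^{o(n)}$. This must hold outside an event rarer than the one in Theorem~\ref{thm:main}. We show that only $O(\sqrt n)$ primes, and no large prime power, can divide $n/\log^2n$ of the coordinates. Here we adapt the dissociated sets of Tao and Vu \cite{TV09}, the tracking of prime divisors of a minor from Nguyen and Wood \cite{NW22}, and the level-set and container arguments of \cite{Hal77,NV11,CMMM21}.

\textbf{Anticoncentration}: We need every null vector to be essentially as anticoncentrated as possible once $\mc S_K$ fails. We follow Tikhomirov's scheme of thresholds and inversion of randomness \cite{Tik20}, restricted to typical rows as in \cite{LT22,JSS21}. We run it modulo powers of a fixed prime, so that no rounding is needed and almost-constant vectors require no separate treatment. Moment and Fourier arguments for inversion of randomness over $\mb R$ appear in \cite{HSW26,Gon26}.

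\subsection{Notation}
The atoms of $\xi$ are $a_1,\dots,a_k$, with probabilities $\vec p=(p_1,\dots,p_k)$, the least of which is $p_{\min}$. We write $H=H(\xi)\le\log k$ and $M=M_n(\xi)$, and $X$ denotes a vector of $n$ independent copies of $\xi$. Over any ring, $\ang{u,x}=\sum_iu_ix_i$. A \emph{null vector} is a nonzero $x$ with $Mx=0$ or $x\tp M=0$. For $t\in\mb R/\mb Z$, $\snorm t$ is the distance from $t$ to $0$, and characters of finite abelian groups take values in $\mb R/\mb Z$.

Implied constants may depend on $\xi$ and on a parameter $\epsilon$ fixed in Section~\ref{sec:inversion}, and $n$ is large in terms of all fixed parameters. An event is \emph{negligible} if its probability is $O(k^{-2n})$.

\subsection{Organization}
Section~\ref{sec:prelim} moves the problem to a number field and treats sparse vectors. Section~\ref{sec:inversion} proves the anticoncentration estimate, Section~\ref{sec:heights} controls common divisors, and Section~\ref{sec:gap} proves the gap principle. Section~\ref{sec:deduction} combines these to give the results stated above.

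\section{Preliminaries}\label{sec:prelim}

Put $c_0=8p_1p_2$, and fix an integer $K$ with
\begin{equation}\label{eq:K}
\sqrt{\pi/(c_0K)}\le1/(32k^6).
\end{equation}
We will prove Theorem~\ref{thm:main} for this $K$, which depends only on $\vec p$.

\subsection{Passing to a number field}
Let $\Delta$ be the product of all nonzero numbers among the differences $a_i-a_j$ and the determinants of matrices of order at most $K$ with entries in $\supp\xi$. By the Nullstellensatz, the quotient of $\mb Q[a_1,\dots,a_k,\Delta^{-1}]$ by a maximal ideal is a number field $F$. The quotient map keeps the atoms distinct, sends singular matrices to singular matrices, and preserves the rank of any $K$ rows or columns. It therefore suffices to prove Theorem~\ref{thm:main} for the image of $\xi$. After multiplying by an integer, \emph{we assume until Section~\ref{sub:corollaries} that the $a_i$ lie in the ring of integers $\mc O$ of $F$}. Null vectors are taken in $F^n$, and $\Delta\in\mc O$ is defined from the new atoms.

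Call a nonzero prime ideal $\fp$ of $\mc O$ \emph{good} if $\Delta\notin\fp$ and $\mc O/\fp$ has characteristic at least $32k^6$. All but finitely many primes are good. Modulo a good prime the atoms are distinct, and on $\mc S_K^c$ any $K$ rows or columns remain independent.

Let $D=[F:\mb Q]$. By a \emph{place} $v$ we mean one of the $D$ embeddings $\sigma\colon F\to\mb C$, with $|z|_\sigma=|\sigma(z)|$, or a prime $\fp$, with $|z|_\fp=|\mc O/\fp|^{-\operatorname{ord}_\fp z}$. The product formula says that $\prod_v|z|_v=1$ for $z\ne0$. It implies that
\begin{equation}\label{eq:liouville}
\text{if }0\neq z\in\mc O\text{ and }|z|_v\le L\text{ for all }v,\text{ then }|z|_v\ge L^{-D}\text{ for all }v.
\end{equation}

\begin{definition}
For a nonzero vector $x$ over $F$, let $\snorm x_v=\max_i|x_i|_v$. The \emph{height} of $x$ is $\hgt(x)=\prod_v\snorm x_v$.
\end{definition}

The height is unchanged by scaling. For a given $v$ we can arrange $\snorm x_v=1$ by dividing by a largest coordinate. When $v=\fp$, such a vector can be reduced modulo any power of $\fp$, and it is nonzero modulo $\fp$.

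\subsection{Sparse null vectors modulo a prime}
Let $G$ be the quotient of $\mc O$ by a product of good primes, with repetitions allowed. For a character $\psi$ of $G$ and $g\in G$, squaring and using $1-\cos2\pi t\ge8\snorm t^2$ gives
\begin{equation}\label{eq:fourier}
\big|\mb E\,e^{2\pi i\psi(\xi g)}\big|\le\exp\big(-c_0\snorm{\psi((a_1-a_2)g)}^2\big).
\end{equation}
Since $a_1-a_2$ is a unit of $G$, Fourier inversion shows that for $w\in G^n$,
\begin{equation}\label{eq:rhobar}
\mb P[\ang{X,w}=0]\le\overline\rho(w):=\mb E_{\psi\in\widehat G}\exp\Big(-c_0\sum_i\snorm{\psi(w_i)}^2\Big).
\end{equation}

\begin{lemma}\label{lem:sparse}
Let $\fp$ be good. The probability that $\mc S_K$ fails and $M$ has a null vector over $\mc O/\fp$ with at most $n/2$ nonzero coordinates is at most $2k^{-3n}$.
\end{lemma}
\begin{proof}
Let $q$ be the characteristic of $\mc O/\fp$. If $w$ has $s\ge K$ nonzero coordinates, then by H\"older's inequality and \eqref{eq:K},
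\[\overline\rho(w)\le\frac1q\sum_{j=0}^{q-1}e^{-c_0s\snorm{j/q}^2}\le\frac1q+\sqrt{\frac\pi{c_0s}}\le\frac1{16k^6}.\]
Consider a minimal set of columns which is dependent modulo $\fp$, of size $s$ with $K<s\le n/2$. The dependency has $s$ nonzero coefficients, and some $s-1$ rows determine it up to scaling. The other rows, of which there are at least $n/2$, must be orthogonal to it. A union bound over the columns and the $s-1$ rows gives probability at most $4^n(16k^6)^{-n/2}=k^{-3n}$. The same bound holds for dependent rows.
\end{proof}

\section{Inversion of randomness modulo prime powers}\label{sec:inversion}

Fix $\epsilon\in(0,H/3)$. Call $u\in(\supp\xi)^n$ \emph{typical} if $\mb P[X=u]\le e^{-(H-\epsilon)n}$. By Hoeffding's inequality, $X$ is atypical with probability $e^{-\Omega(n)}$. Hence there is a constant $T$ such that, outside a negligible event, $M$ has at most $T$ atypical rows and at most $T$ atypical columns. For a vector $x$ over $F$ or over a quotient of $\mc O$, define
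\[\rho(x)=\max_t\mb P[X\text{ is typical}\wedge\ang{X,x}=t].\]
This section is devoted to the following structure theorem.

\begin{theorem}\label{thm:structure}
Outside $\mc S_K$ and a negligible event, every null vector $x$ of $M$ has more than $n/2$ nonzero coordinates and satisfies $\rho(x)\le e^{-(H-3\epsilon)n}$.
\end{theorem}

Infinitely many rational primes split completely in $F$. Fix a good prime $\fq$ above such a prime $q$, so that $\mc O/\fq^j=\mb Z/q^j\mb Z$ for all $j$. Below, $N$ denotes a power $q^j$ with $j\ge1$, and $\mb Z_N=\mb Z/N\mb Z$.

\subsection{Counting concentrated vectors}
We first prove an estimate which loses a small exponential factor.

\begin{lemma}\label{lem:moment}
Fix $\delta,\Lambda>0$. Let $I\subseteq[n]$ and $E\subseteq\mb Z_N$. Let $\mu$ be a measure on $(\supp\xi)^I$ of total mass at most $1$, all of whose atoms have mass at most $\kappa$. For $x$ uniform in $\mb Z_N^I$,
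\[\mb P_x\big[\mu\{u:\ang{u,x}\in E\}>e^{\delta n}(|E|/N+\kappa)\big]\le e^{-\Lambda n}.\]
\end{lemma}
\begin{proof}
Fix an integer $r\ge(\Lambda+1)/\delta$, and expand the $r$th moment as a sum over tuples $(u_1,\dots,u_r)$. Call $u_l$ free if its reduction modulo $q$ is outside the span of its predecessors. The values $\ang{u_l,x}$ at the free vectors are independent and uniform, so each contributes a factor $|E|/N$. Given $u_1,\dots,u_{l-1}$, the non-free choices of $u_l$ have total mass at most $q^r\kappa$. Summing over $u_r,\dots,u_1$ in turn gives
\[\mb E_x\,\mu\{u:\ang{u,x}\in E\}^r\le(|E|/N+q^r\kappa)^r.\]
By Markov's inequality, the probability in question is at most $q^{r^2}e^{-r\delta n}\le e^{-\Lambda n}$.
\end{proof}

Fourier decay on a separate block of coordinates removes the loss.

\begin{proposition}\label{prop:inversion}
Fix $\Lambda>0$, and let $N\le e^{(H-2\epsilon)n}$. At most $e^{-\Lambda n}N^n$ vectors $x\in\mb Z_N^n$ have at least $n/2$ unit coordinates and satisfy $\rho(x)>3/N$.
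\end{proposition}
\begin{proof}
Choose $\eta\in(0,1/4)$ with $p_{\min}^{-2\eta}\le e^\epsilon$, and let $m=\lfloor\eta n\rfloor$. Fix a partition $[n]=I_1\cup I_2\cup I_3$ with $|I_2|=|I_3|=m$. Let $x$ have independent coordinates, uniform among the units of $\mb Z_N$ on $I_2$ and uniform in $\mb Z_N$ elsewhere. There are at most $2^n$ choices of $I_2$, so it suffices to show that
\begin{equation}\label{eq:goal}
\mb P_x[\rho(x)>3/N]\le2^{-n}e^{-\Lambda n}.
\end{equation}

Let $\mu_2,\mu_3$ be the laws of $X_{I_2},X_{I_3}$. Let $\mu_1$ be the law of $X_{I_1}$ with all atoms of mass greater than $1/N$ deleted. If $u$ is typical, then
\[\mb P[X_{I_1}=u_{I_1}]\le p_{\min}^{-2m}e^{-(H-\epsilon)n}\le1/N.\]
Thus $\rho(x)\le\snorm{f_1*f_2*f_3}_\infty$, where $f_l$ is the image of $\mu_l$ under $u\mapsto\ang{u,x_{I_l}}$. Put $\Lambda'=\Lambda+H+2$.

\textbf{Step 1:} Let $\theta\in\mb Z_N$ be nonzero and $i\in I_2$. Then $\theta(a_1-a_2)x_i/N$ is uniform among the elements of $\mb R/\mb Z$ of some fixed order $q^h>1$. There are at least $q^h/2$ such elements, and at most $2\gamma q^h$ of them lie within $\gamma$ of $0$. By \eqref{eq:fourier} and a union bound, for $\gamma<1/4$ we have
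\[\max_{\theta\ne0}|\widehat{f_2}(\theta)|\le\exp(-c_0\gamma^2m/2)\]
except with probability $N2^m(4\gamma)^{m/2}$. Choose a constant $\gamma>0$ which makes this probability at most $e^{-\Lambda'n}$. Then choose a constant $\delta>0$ such that both $\exp(-c_0\gamma^2m/2)$ and $\snorm{\vec p}_\infty^m$ are at most $e^{-3\delta n}$.

\textbf{Step 2:} Lemma~\ref{lem:moment}, applied to each singleton, gives $\snorm{f_1}_\infty\le2e^{\delta n}/N$ except with probability $Ne^{-\Lambda'n}$. The function $g=f_1*f_2$ obeys the same bound, and its mean $\overline g$ is at most $1/N$. By Parseval's identity and Step~1,
\[\sum_t(g(t)-\overline g)^2\le e^{-6\delta n}\sum_tf_1(t)^2\le2e^{-5\delta n}/N.\]
Hence the set $E=\{t:g(t)>2/N\}$ has $|E|/N\le2e^{-5\delta n}$.

\textbf{Step 3:} The set $E$ is independent of $x_{I_3}$. By Lemma~\ref{lem:moment}, except with probability $Ne^{-\Lambda'n}$, every $t$ satisfies
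\[f_3(t-E)\le e^{\delta n}(2e^{-5\delta n}+e^{-3\delta n})\le3e^{-2\delta n}.\]
It follows that
\[g*f_3(t)\le\frac2N+\frac{2e^{\delta n}}N\cdot3e^{-2\delta n}\le\frac3N.\]
The three steps fail with total probability at most $(2N+1)e^{-\Lambda'n}$, which gives \eqref{eq:goal}.
\end{proof}

\subsection{The threshold argument}
\begin{proof}[Proof of Theorem~\ref{thm:structure}]
By symmetry, consider $x$ with $Mx=0$. Normalize so that $\snorm x_\fq=1$, and let $x^{(j)}$ be the reduction of $x$ modulo $\fq^j$. By Lemma~\ref{lem:sparse}, we may assume that more than $n/2$ coordinates of $x$ are nonzero modulo $\fq$. We may also assume that at most $T$ rows are atypical.

The numbers $\rho(x^{(j)})$ are non-increasing in $j$ and lie between $\rho(x)$ and $1$. If $\rho(x)>e^{-(H-3\epsilon)n}$, then $\rho(x^{(j)})>3q^{-j}$ for the largest $j$ with $q^j\le e^{(H-2\epsilon)n}$. Now take the \emph{least} $j$ with $\rho(x^{(j)})>3q^{-j}$, and put $N=q^j$. Then $j\ge1$ and
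\[3/N<\rho(x^{(j)})\le3q/N.\]
By the lower bound and Proposition~\ref{prop:inversion}, there are at most $e^{-\Lambda n}N^n$ possibilities for $x^{(j)}$. By the upper bound, each is orthogonal to $n-T$ typical rows with probability at most $n^T(3q/N)^{n-T}$. Summing over the $O(n)$ values of $j$ gives
\[O(n^{T+1})(3q)^ne^{THn-\Lambda n},\]
which is $O(k^{-2n})$ for a large enough constant $\Lambda$.
\end{proof}

\section{Heights of pairs of coordinates}\label{sec:heights}

Let $\mc G$ be the event that $\mc S_K$ fails, the conclusion of Theorem~\ref{thm:structure} holds, and at most $T$ rows and at most $T$ columns are atypical. This event is invariant under transposition, and $\mc S_K^c\setminus\mc G$ is negligible. We now show that two coordinates of a null vector carry nearly all of its height.

\begin{proposition}\label{prop:pair}
On $\mc G$, outside a negligible event, the following holds. If $M$ has rank $n-1$ and left null vector $y$, then there are $i\ne j$ such that rows $i$ and $j$ are typical, $y_iy_j\ne0$, and
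\[\hgt(y)\le e^{\epsilon n}\hgt(y_i,y_j).\]
\end{proposition}

Throughout this section,
\[\ell=\lceil n/\log^2n\rceil,\qquad d=\lceil\log^3n\rceil,\qquad\tau=\exp(-\log^5n).\]
All estimates are uniform in the place $v$.

\subsection{Very small coordinates}

\begin{lemma}\label{lem:dissociated}
Suppose that $\mc G$ holds, and let $y$ be a left null vector with $\snorm y_v=1$. Then there is a set $U\subseteq[n]$ of size $d$ such that
\begin{equation}\label{eq:dissociated}
\Big|\sum_{i\in U}z_iy_i\Big|_v>\sqrt\tau\qquad\text{for all nonzero }z\in\{-1,0,1\}^U.
\end{equation}
\end{lemma}
\begin{proof}
Let $U$ be maximal subject to \eqref{eq:dissociated} and $\snorm{y_U}_v=1$. Property \eqref{eq:dissociated} passes to subsets, so suppose for contradiction that $|U|<d$. By maximality, $y=Zy_U+w$, where $\snorm w_v\le\sqrt\tau$ and $Z\in\{-1,0,1\}^{[n]\times U}$ is a matrix whose rows indexed by $U$ form the identity.

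We claim that $M\tp Z$ is injective. Otherwise $Zb$ is a left null vector for some $b\ne0$. But $\ang{X,Zb}$ is determined by $Z\tp X$, which takes at most $(2n+1)^{kd}$ values. This gives $\rho(Zb)\ge e^{-o(n)}$, contrary to $\mc G$.

Hence $M\tp Z$ has an invertible $|U|\times|U|$ submatrix. Its entries lie in $\mc O$ and have absolute value $O(n)$ at every place. By Cramer's rule and \eqref{eq:liouville}, the entries of its inverse have absolute value at most $n^{O(d)}$ at $v$. Since $M\tp Zy_U=-M\tp w$, we get
\[1=\snorm{y_U}_v\le n^{O(d)}\sqrt\tau<1,\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:small}
On $\mc G$, outside a negligible event, for every left null vector $y$ and every place $v$, fewer than $\ell$ indices $i$ satisfy $|y_i|_v\le\tau\snorm y_v$.
\end{lemma}
\begin{proof}
Suppose that $I$ is a set of $\ell$ such indices, and let $A$ be the $(n-\ell)\times n$ matrix of rows outside $I$. If $\rank A<n-\ell$, replace $y$ by a left null vector vanishing on $I$, and replace $v$ by an embedding. Normalize so that $\snorm y_v=1$, and let $y'$ be the restriction of $y$ to $[n]\setminus I$. Every column $w$ of $A$ satisfies $|\ang{w,y'}|_v=O(n\tau)$.

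Among the minors of $A$ of order $\rank A$, take one of largest absolute value at $v$. Extend its set of columns to a set $J$ of size $n-\ell$, and let $A_J$ be the corresponding square submatrix. By Cramer's rule, every column of $A$ lies in
\[P=\{A_Jb:b\in F^J,\ \snorm b_v\le1\}.\]
If $v$ is a prime $\fp$, then $\det A_J\neq0$. In that case $\fp$ divides $\det A_J$, because $y'$ reduces to a left null vector of $A_J$ modulo $\fp$.

We claim that a fresh random column lies in $P$ with probability at most $(1-p_{\min})^d$. Every $w\in P$ has $|\ang{w,y'}|_v\le n^3\tau$. The set $U$ from Lemma~\ref{lem:dissociated} is disjoint from $I$. Write the law of $\xi$ as a mixture in which the uniform law on $\{a_1,a_2\}$ has weight $2p_{\min}$. Condition on the set $U'\subseteq U$ of coordinates drawn from this component, and on all coordinates outside $U'$. By \eqref{eq:dissociated} and \eqref{eq:liouville}, the values of $\ang{w,y'}$ for two different remaining outcomes differ at $v$ by more than $|a_1-a_2|_v\sqrt\tau>2n^3\tau$. So at most one of the $2^{|U'|}$ outcomes lies in $P$. Since $\mb E2^{-|U'|}=(1-p_{\min})^d$, the claim follows.

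For the union bound, fix $I$ and $J$, and reveal $A_J$. The place $v$ is an embedding or a prime divisor of a nonzero determinant of norm $n^{O(n)}$. This leaves $O(n\log n)$ choices of $v$, and each determines $P$. We need only consider those $P$ which have probability at most $(1-p_{\min})^d$. The other $\ell$ columns of $A$ are independent of $A_J$ and must all lie in $P$. The total probability is at most
\[4^n\cdot O(n\log n)\cdot(1-p_{\min})^{d\ell}=e^{-\Omega(n\log n)}.\qedhere\]
\end{proof}

\subsection{Primes dividing many coordinates}
Lemma~\ref{lem:small} handles primes of large norm. A single smaller prime may well divide $\ell$ coordinates, so we treat many such primes together. We use the following container lemma, in which $\overline\rho$ is defined by the formula in \eqref{eq:rhobar}.

\begin{lemma}\label{lem:containers}
Let $G$ be an abelian group with $2\le|G|\le\exp(\log^8n)$. There is a family $\mc B$ of $e^{o(n)}$ nonempty subsets of $G$ with the following property. For every $w\in G^n$, some $B\in\mc B$ contains $w_i$ for all but at most $n^{3/4}$ indices $i$ and satisfies one of the following:
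\begin{enumerate}
\item $B$ is a subgroup and $\overline\rho(w)\le2/|B|$;
\item $\overline\rho(w)\le n^{-1/6}/|B|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $\Gamma=G$ and $J=[n]$. As long as a proper subgroup of $\Gamma$ contains $w_i$ for all but at most $\sqrt n$ indices $i\in J$, replace $\Gamma$ by that subgroup and remove the exceptional indices from $J$. At most $\sqrt n\log_2|G|$ indices are removed in total. At the end, every nontrivial character of $\Gamma$ is nonzero at $w_i$ for more than $\sqrt n$ indices $i\in J$.

For $\psi\in\widehat\Gamma$, let $W(\psi)=\sum_{i\in J}\snorm{\psi(w_i)}^2$. Put $t=c_0^{-1}\log|G|$ and $S=\{\psi:W(\psi)\le t\}$. Then
\[\overline\rho(w)\le\mb E_{\psi\in\widehat\Gamma}\,e^{-c_0W(\psi)}\le\frac{|S|+1}{|\Gamma|}\le\frac{2|S|}{|\Gamma|}.\]
If $S=\{0\}$, take $B=\Gamma$.

Otherwise let $m=\lceil n^{1/5}\rceil$, and let $S'$ be the $m$-fold sumset of $S$. The function $\sqrt W$ is subadditive, so $W\le m^2t=o(\sqrt n)$ on $S'$. On the other hand, $1-\cos2\pi\theta\le2\pi^2\snorm\theta^2$ shows that $W$ has average at least $\sqrt n/(2\pi^2)$ on every nontrivial subgroup of $\widehat\Gamma$. Thus $S'$ contains no nontrivial subgroup. As $0\in S'$, the stabilizer of $S'$ is trivial, and so is that of each shorter sumset. Kneser's theorem \cite[Theorem~5.5]{TVbook} states that $|Y+Y'|\ge|Y|+|Y'|-1$ whenever $Y+Y'$ has trivial stabilizer. Iterating it gives $|S'|\ge m|S|/2$.

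For $g\in\Gamma$, let $\varphi(g)=\mb E_{\psi\in S'}\cos2\pi\psi(g)$. By Hoeffding's inequality, there is a list of $O(\log|G|)$ characters in $S'$ for which the corresponding average $\widetilde\varphi$ is within $1/4$ of $\varphi$ everywhere. Take $B=\{g\in\Gamma:\widetilde\varphi(g)\ge1/2\}$. By Parseval's identity,
\[|B|\le16\sum_{g\in\Gamma}\varphi(g)^2\le\frac{16|\Gamma|}{|S'|}\le\frac{32|\Gamma|}{m|S|}.\]
Hence $\overline\rho(w)\le64/(m|B|)$, which gives (2). Also $\sum_{i\in J}(1-\widetilde\varphi(w_i))\le2\pi^2m^2t$, so $w_i\in B$ for all but $o(\sqrt n)$ indices $i\in J$.

Finally, $B$ is specified by at most $\log_2|G|$ generators of $\Gamma$ and by the list of characters. This leaves $|G|^{O(\log|G|)}=e^{o(n)}$ possibilities.
\end{proof}

Call a prime $\fp$ \emph{heavy} for $y$ if at least $\ell$ indices $i$ satisfy $|y_i|_\fp<\snorm y_\fp$.

\begin{lemma}\label{lem:heavy}
On $\mc G$, outside a negligible event, every left null vector has at most $2D\sqrt n$ heavy primes.
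\end{lemma}
\begin{proof}
By Lemma~\ref{lem:small}, we may assume that all heavy primes have norm less than $1/\tau$. There are at most $D/\tau=e^{o(n)}$ primes of such norm. By Lemma~\ref{lem:sparse}, we may also assume that modulo each good prime among them, every null vector has more than $n/2$ nonzero coordinates.

Suppose that $y$ has more than $2D\sqrt n$ heavy primes, and let $r=\lceil\log^2n\rceil$. We can then choose heavy primes $\fp_1,\dots,\fp_r$ whose residue characteristics are distinct and exceed $\sqrt n$. These primes are good. Put $G_l=\mc O/\fp_l$ and
\[G=\mc O/\fp_1\cdots\fp_r=G_1\oplus\dots\oplus G_r,\]
so that $\log|G|\le\log^8n$. Normalize and reduce $y$ separately at each $\fp_l$. This gives $w\in G^n$ with $w\tp M=0$, such that each of the $r$ components of $w$ has at least $\ell$ zero coordinates and more than $n/2$ nonzero coordinates. By \eqref{eq:rhobar}, it suffices to bound the sum of $\overline\rho(w)^n$ over all choices of the primes and all $w$ with this pattern of coordinates.

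Fix the primes, the container $B$ from Lemma~\ref{lem:containers}, a set of $\lfloor n^{3/4}\rfloor$ indices including all those with $w_i\notin B$, and the values of $w$ on this set. There are $e^{o(n)}$ choices. The remaining coordinates lie in $B$, so the vectors in case (2) contribute at most $n^{-n/6}$.

In case (1), the groups $G_l$ have coprime orders, so $B=\bigoplus_l(B\cap G_l)$. Each summand is nontrivial, since each component of $w$ has more than $n/2$ nonzero coordinates. Each summand therefore has more than $\sqrt n$ elements. If the remaining coordinates are chosen uniformly from $B$, then the $r$ components are independent. Each must have at least $h=\lceil\ell/2\rceil$ zeros among these coordinates, which happens with probability at most
\[\binom nh n^{-h/2}\le\Big(\frac{2e\log^2n}{\sqrt n}\Big)^h\le n^{-\ell/6}.\]
As $r\ell\ge n$, case (1) contributes at most $|B|^nn^{-n/6}(2/|B|)^n=2^nn^{-n/6}$. The total is $e^{-\Omega(n\log n)}$.
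\end{proof}

\subsection{Choosing the pair}
\begin{proof}[Proof of Proposition~\ref{prop:pair}]
Assume the conclusions of Lemmas~\ref{lem:small} and~\ref{lem:heavy}. The vector $y$ is proportional to a vector of cofactors of $M$, so $\log\hgt(y)=O(n\log n)$. Let $I$ be the set of $i$ such that row $i$ is typical and $y_i\ne0$. On $\mc G$ we have $|I|\ge n/2-T$. For $i\in I$, put
\[\lambda_v(i)=\log\big(\snorm y_v/|y_i|_v\big)\ge0.\]
The product formula gives $\sum_v\lambda_v(i)=\log\hgt(y)$.

Let $b_v=\log^5n$ if $v$ is an embedding or a heavy prime, and let $b_v=0$ otherwise. For each $v$, fewer than $\ell$ indices $j$ have $\lambda_v(j)>b_v$. Fix $i\in I$, and choose $j$ uniformly from $I\setminus\{i\}$. Then
\begin{align*}
\mb E_j\log\frac{\hgt(y)}{\hgt(y_i,y_j)}&=\sum_v\mb E_j\min(\lambda_v(i),\lambda_v(j))\\
&\le\sum_vb_v+\frac{3\ell}n\sum_v\lambda_v(i)=O\Big(\sqrt n\log^5n+\frac n{\log n}\Big).
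\end{align*}
This is less than $\epsilon n$, so some $j$ has the required property.
\end{proof}

\section{The gap principle}\label{sec:gap}

This section is deterministic. Fix $i\ne j$, a number $R\ge1$, and an $(n-2)\times n$ matrix $A$ with entries in $\supp\xi$ and rows indexed by $[n]\setminus\{i,j\}$. A \emph{completion} of $A$ is obtained by inserting rows $i$ and $j$ with entries in $\supp\xi$.

\begin{definition}
A line $Fx\subseteq F^n$ is an \emph{$R$-candidate} for $A$ if it is the right kernel of a completion of rank $n-1$ whose left null vector $y$ satisfies $(y_i,y_j)\ne0$ and $\hgt(x)\le R\hgt(y_i,y_j)$.
\end{definition}

\begin{proposition}\label{prop:gap}
There are $O(R^2n^{2D})$ $R$-candidates for $A$.
\end{proposition}
\begin{proof}
If a candidate exists, then $\rank A=n-2$, since a dependency among the rows of $A$ would give a left null vector with $y_i=y_j=0$. So all candidates lie in the two-dimensional space $\ker A$.

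Let $Fx$ and $Fx'$ be distinct candidates, labeled so that $\hgt(x')\le\hgt(x)$. Let $M_0$ be a completion witnessing that $Fx$ is a candidate, with left null vector $y$. The vector $M_0x'$ is nonzero, supported on $\{i,j\}$, and orthogonal to $y$. It is therefore a multiple of $y_je_i-y_ie_j$, and
\begin{equation}\label{eq:gap}
\hgt(M_0x')=\hgt(y_i,y_j)\ge\hgt(x)/R\ge\hgt(x')/R.
\end{equation}

At each prime we have $\snorm{M_0x'}_\fp\le\snorm{x'}_\fp$, since $M_0$ has entries in $\mc O$. For an embedding $\sigma$, let $\theta_\sigma\le1$ be the sine of the angle between the complex lines spanned by $\sigma(x)$ and $\sigma(x')$. The rows of $\sigma(M_0)$ have Euclidean length $O(\sqrt n)$ and annihilate $\sigma(x)$. Hence
\[\snorm{M_0x'}_\sigma\le Cn\,\theta_\sigma\snorm{x'}_\sigma\]
for a constant $C=C(\xi)\ge1$. Multiplying over all places and comparing with \eqref{eq:gap}, we find that $\theta_\sigma\ge R^{-1}(Cn)^{-D}$ for every $\sigma$.

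Fix one embedding $\sigma$. The lines in the complex plane $\ker\sigma(A)$ form a two-dimensional sphere, on which the sine of the angle is the chordal metric. A $\theta$-separated subset of this sphere has $O(\theta^{-2})$ points.
\end{proof}

\begin{remark}
This step is what limits the exponent in Theorem~\ref{thm:main} to $2H$. If three rows are deleted, then $M_0x'$ is confined only to a plane, and its height is no longer determined by $y$. We do not know how to bound the number of candidates in that setting when $x$ and $y$ have comparable heights.
\end{remark}

\section{Deduction of the main results}\label{sec:deduction}

\subsection{Proof of Theorem~\ref{thm:main}}
Since $\mc S_K^c\setminus\mc G$ is negligible, we may work on $\mc G$. Write $A_{ij}$ for $M$ with rows $i$ and $j$ deleted. Given $A_{ij}$ and a vector $x$ with $\rho(x)\le e^{-(H-3\epsilon)n}$, the probability that rows $i$ and $j$ are both typical and orthogonal to $x$ is at most
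\begin{equation}\label{eq:two-rows}
e^{-2(H-3\epsilon)n}.
\end{equation}
On $\mc G$, every null vector satisfies this bound on $\rho$.

\textbf{Case I:} $\rank M\le n-2$. No left null vector vanishes on all the typical rows. Hence there are typical rows $i,j$ for which $y\mapsto(y_i,y_j)$ maps the left kernel onto $F^2$. These two rows lie in the span of the others, so $\ker A_{ij}=\ker M$. Choose a nonzero vector of $\ker A_{ij}$ as a function of $A_{ij}$ alone, and apply \eqref{eq:two-rows} to it. This case contributes at most $n^2e^{-2(H-3\epsilon)n}$.

\textbf{Case II:} $\rank M=n-1$. Let $x$ and $y$ be the right and left null vectors. Transposition preserves both $\mc G$ and the law of $M$, so at the cost of a factor $2$ we may assume $\hgt(x)\le\hgt(y)$. By Proposition~\ref{prop:pair}, outside a negligible event there are typical rows $i,j$ such that $Fx$ is an $e^{\epsilon n}$-candidate for $A_{ij}$. The set of candidates depends only on $A_{ij}$. By Proposition~\ref{prop:gap} and \eqref{eq:two-rows}, this case contributes at most
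\[O(n^{2D+2})\,e^{2\epsilon n}e^{-2(H-3\epsilon)n}+O(k^{-2n}).\]

As $H\le\log k$, the total is at most $e^{-(2H-9\epsilon)n}$ for large $n$. The constant $K$ does not depend on $\epsilon$, so the theorem follows.\qed

\subsection{Proofs of the corollaries}\label{sub:corollaries}
We return to the original real distribution $\xi$, and we identify nonzero vectors which are proportional. For nonzero $z\in\mb R^n$, let $\beta(z)=\mb P[\ang{X,z}=0]\le\snorm{\vec p}_\infty$. Each of the events $Mz=0$ and $z\tp M=0$ has probability $\beta(z)^n$.

Call $z$, with support $S$, a \emph{circuit} if the hyperplane $z_S^\perp\subseteq\mb R^S$ is spanned by its points in $(\supp\xi)^S$. For signs, these correspond to the novel partitions of \cite{AD13}. A null vector of minimal support is a circuit. Up to permuting coordinates, there are finitely many circuits of each support size.

We need two bounds on intersections. Let $z,w$ have at most $K$ nonzero coordinates. The rows outside $\supp w$ and the columns outside $\supp z$ impose conditions on disjoint sets of entries, so
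\begin{equation}\label{eq:opposite}
\mb P[Mz=0\wedge w\tp M=0]\le(\beta(z)\beta(w))^{n-K}.
\end{equation}
If $z,w$ are not proportional, then the equations $\ang{X,z}=\ang{X,w}=0$ determine two coordinates of $X$ from the others, so
\begin{equation}\label{eq:same}
\mb P[Mz=Mw=0]\le\snorm{\vec p}_\infty^{2n}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:signs}]
If two nonzero coordinates $z_i,z_j$ have different absolute values, then the four sums $\pm z_i\pm z_j$ are distinct, and $\beta(z)\le1/4$. Otherwise $z$ is one of the $2^{s-1}\binom ns$ vectors with $s$ nonzero coordinates of equal absolute value. In that case $\beta(z)=0$ for odd $s$, and $\beta(z)=2^{-s}\binom s{s/2}$ for even $s$. The latter exceeds $1/4$ only for $s=2,4,6,8$, where it equals $1/2$, $3/8$, $5/16$, and $35/128$.

Counting left and right null vectors of these four types gives the four displayed terms. By \eqref{eq:opposite}, \eqref{eq:same}, and the Bonferroni inequalities, their sum is within $n^{O(1)}4^{-n}$ of the probability that such a null vector exists. All other circuits with at most $K$ nonzero coordinates contribute $O(n^K4^{-n})$. Theorem~\ref{thm:main}, with $H=\log2$, bounds the rest.
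\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:general}]
Call the vectors $e_i$ and $e_i\pm e_j$ ($i\neq j$) \emph{elementary}, so that $\mc E$ is the event that there is an elementary null vector. Define $\beta_\xi$ to be the largest value of $\beta(z)$ over non-elementary circuits of all lengths. Define $Q_\xi(n)$ to be twice the number of non-elementary circuits in $\mb R^n$ which attain this value.

The vector $e_1+e_2-e_3-e_4$ is a circuit. Considering its solutions $(a,b,a,b)$ and $(a,b,b,a)$, and then using Jensen's inequality, we get
\[\beta(e_1+e_2-e_3-e_4)\ge2\snorm{\vec p}_2^4-\snorm{\vec p}_4^4>\snorm{\vec p}_2^4\ge e^{-2H}.\]
The Kolmogorov--Rogozin inequality \cite{Rog61} gives $\beta(z)=O(|\supp z|^{-1/2})$. So the maximum is attained, $\beta_\xi>e^{-2H}$, and the maximizers have bounded support. In particular, $Q_\xi$ is a nonzero polynomial. Enlarge $K$ so that it bounds these supports.

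For $z_1z_2\ne0$, the Cauchy--Schwarz inequality gives $\mb P[z_1\xi+z_2\xi'=t]\le\snorm{\vec p}_2^2$. Equality requires $z_1\xi$ and $t-z_2\xi$ to have the same law, which forces $|z_1|=|z_2|$ and determines $t$. A non-elementary vector either has two nonzero coordinates of different absolute values, or has a third nonzero coordinate over which we may average. In both cases the inequality becomes strict. Hence $\beta_\xi<\snorm{\vec p}_2^2=\mb P[\xi=\xi']$.

The upper bound in \eqref{eq:next} now follows from Theorem~\ref{thm:main} and a union bound over the non-elementary circuits with at most $K$ nonzero coordinates.

For the lower bound, let $z$ be a maximizer, and let $w$ be an elementary vector or a different maximizer. Some point of $(\supp\xi)^n$ is orthogonal to $z$ but not to $w$. Indeed, if $\supp w\subseteq\supp z$, this follows from the definition of a circuit. Otherwise we can vary a coordinate in $\supp w\setminus\supp z$. Therefore
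\[\mb P[Mz=Mw=0]\le(\beta_\xi-p_{\min}^{2K})^n.\]
Together with \eqref{eq:opposite}, this shows that, given $Mz=0$, with probability $1-O(e^{-cn})$ there is no elementary null vector and no further maximizing null vector on either side. The same holds given $z\tp M=0$. Summing over these $Q_\xi(n)$ disjoint events proves \eqref{eq:next}.

Finally, \eqref{eq:opposite}, \eqref{eq:same}, and the Bonferroni inequalities give
\[\mb P[\mc E]=2n\mb P[\xi=0]^n+n(n-1)\big(\mb P[\xi=\xi']^n+\mb P[\xi=-\xi']^n\big)+O(n^4\snorm{\vec p}_\infty^{2n}).\]
Both $\snorm{\vec p}_\infty^2$ and $\beta_\xi$ are less than $\mb P[\xi=\xi']$, so \eqref{eq:jss} follows.
\end{proof}

\end{document}
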